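\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\bb}{b_1^{(2)}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{Spaces of orderings of groups with positive first $\ell^2$-Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
It is proved that a group with positive first $\ell^2$-Betti number has no
isolated left orderings. This settles the question of isolated orderings for
non-abelian limit groups and for one-relator groups with at least three
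generators. The proof uses the compactness of the space of orderings to turn
inequalities in a group into linear equations over its algebra of affiliated
operators.
\end{abstract}

\maketitle

\section{Isolated orderings}

Throughout, $G$ is a non-trivial countable group. A left ordering $<$ of $G$ is
determined by its positive cone $P=\{g: g>1\}.$ Sikora \cite{Si} gave the set
$LO(G)$ of left orderings a topology, in which a basic neighborhood of $<$
consists of the orderings that keep a given finite set $F\subset P$ positive. He
showed that $LO(G)$ is compact, metrizable and totally disconnected. A non-empty
closed subset of $LO(G)$ is therefore a Cantor set exactly when it has no
isolated points.

It is a basic problem to decide which groups have isolated orderings. Braid
groups have them \cite{DD}, and so does $F_n\times\Z$ for even $n$ \cite{MMRT}.
There are none on non-abelian free groups \cite{Mc,Na}, on free products
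\cite{Ri}, or on closed hyperbolic surface groups and amalgams $F_n*_{\Z}F_m$
with $n+m\geq 3$ \cite{ABR}. The proofs of these results use the freedom to alter
an action on an ordered set, which comes from the particular form of the
presentation. For non-abelian limit groups it was shown in \cite{AABR} that no
positive cone is finitely generated, which excludes the simplest isolated
orderings. As far as we know, the full question has remained open for limit
groups, and also for one-relator groups with three or more generators.

We show that a single invariant accounts for all of these negative results and
answers both questions. Let $\bb$ denote the first $\ell^2$-Betti number.

\begin{theorem}\label{main}
(1) If $G$ is left-orderable and $\bb(G)>0,$ then $LO(G)$ is a Cantor set.\\
(2) If $H$ is a subgroup of $G$ with $\bb(H)<\bb(G),$ then the extensions to $G$
of any given left ordering of $H$ form either the empty set or a Cantor set.
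\end{theorem}

The proof is completed in Section \ref{s-forced}. From now on we fix a left
ordering $<$ of $G$ with positive cone $P.$

\begin{definition}
A set $F\subset P$ forces $g\in G$ if $g$ is positive in every left ordering in
which all elements of $F$ are positive.
\end{definition}

Thus $<$ is isolated if and only if some finite subset of $P$ forces all elements
of $P.$ Our starting point is the compactness argument of \cite{Si}, in a form
which is a variant of Conrad's criterion \cite{Co}.

\begin{proposition}\label{finite}
If $F$ forces $g,$ then there is a finite set $\Delta\subset P\times P$ with the
following property. For every $\eps:P\to\{\pm1\}$ with $\eps|_F=1$ and
$\eps(g)=-1,$ some $(s,t)\in\Delta$ satisfies
\begin{equation}\label{triangle}
\eps(s)=\eps(t)=-\eps(st).
\end{equation}
\end{proposition}

\begin{proof}
Given $\eps,$ join any two elements $x<y$ of $G$ by an arrow, pointing to $y$ if
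$\eps(x^{-1}y)=1$ and to $x$ otherwise. The arrows are invariant under left
multiplication, so they define a left ordering unless they contain a directed
triangle. A triangle $x<y<z$ is directed precisely when (\ref{triangle}) holds
for $s=x^{-1}y$ and $t=y^{-1}z.$ Hence the open subsets of $\{\pm1\}^P$ defined by
(\ref{triangle}) cover the compact set $\{\eps:\eps|_F=1,\ \eps(g)=-1\}.$ Take a
finite subcover.
\end{proof}

\section{Saturated submodules}

Let $R=\R[P\cup\{1\}]\subset\R[G]$ and let $\m=\R[P],$ a two-sided ideal of $R.$
All modules are left modules. Let $M$ be an $\R[G]$-module.

\begin{definition}
An $R$-submodule $\Lambda\subset M$ is saturated if it contains every finitely
generated $R$-submodule $T\subset M$ such that $T\subset\m T+\Lambda.$
\end{definition}

In other words, Nakayama's lemma holds in $M/\Lambda.$ For an arbitrary
$R$-submodule $\Lambda,$ let $\overline\Lambda$ be the union of all finitely
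generated $T$ with $T\subset\m T+\Lambda.$

\begin{lemma}\label{nakayama}
(1) $\overline\Lambda$ is the smallest saturated $R$-submodule containing
$\Lambda.$\\
(2) Let $\Lambda$ be saturated and let $E$ be a finitely generated $R$-submodule.
If $E\subset\Lambda+\m\,\overline{(\Lambda+E)},$ then $E\subset\Lambda.$
\end{lemma}

\begin{proof}
(1) The family of modules $T$ defining $\overline\Lambda$ is closed under finite
sums and includes $Rm$ for $m\in\Lambda.$ So $\overline\Lambda$ is a submodule
containing $\Lambda,$ and it lies in every saturated submodule containing
$\Lambda.$ If $T$ is finitely generated and $T\subset\m T+\overline\Lambda,$ then
$T\subset\m T+T'$ for one member $T'$ of the family. Then $T+T'$ belongs to the
family as well.

(2) Since $E$ is finitely generated, $E\subset\Lambda+\m T$ for some finitely
generated $T$ with $T\subset\m T+\Lambda+E.$ Then $T\subset\m T+\Lambda,$ so
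$T\subset\Lambda$ and $E\subset\Lambda.$
\end{proof}

Let $\U=\U(G)\supset\C[G]$ be the algebra of operators affiliated with the group
von Neumann algebra. We need the following standard facts, see
\cite[Ch. 1, 6, 8]{Lu}.

\begin{itemize}
\item Every $\U$-module has a dimension in $[0,\infty].$ It is additive in exact
sequences, it is preserved by induction from subgroups, and $\dim\U=1.$
\item $b_i^{(2)}(G)=\dim H_i(G;\U),$ and $b_0^{(2)}(G)=0$ for infinite $G.$
\item An $n\times n$ matrix over $\C[G]$ is invertible over $\U$ if the closure
of its image in $\ell^2(G)^n$ contains a closed invariant subspace isomorphic to
$\ell^2(G)^n.$
\end{itemize}

The next lemma is a matrix version of an argument of Linnell \cite{Li}.

\begin{lemma}\label{linnell}
If $A$ is a square matrix over $\m,$ then $I-A$ is invertible over $\U.$
Consequently, every $\U$-submodule of a $\U$-module is saturated.
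\end{lemma}

\begin{proof}
Let $\rho_1,\dots,\rho_n\in\ell^2(G)^n$ be the rows of $I-A,$ and let $W$ be the
closed span of the vectors $g\rho_i$ with $g>1.$ Every vector of $W$ vanishes at
$1\in G,$ while the values of the $\rho_i$ at $1$ form a basis of $\C^n.$ Hence
the projections of the $\rho_i$ to $W^\perp$ span an $n$-dimensional space $V.$
For $g>1$ we have $gV\subset W,$ so $gV\perp V.$ The translates of $V$ are thus
pairwise orthogonal. They span a copy of $\ell^2(G)^n$ in the closure of the
image of $x\mapsto x(I-A),$ which proves the first claim.

Let $N$ be a $\U$-submodule and let $T\subset\m T+N$ be generated by the entries
of a finite column $m.$ Then $(I-A)m$ has entries in $N$ for some matrix $A$ over
$\m,$ and therefore so does $m.$
\end{proof}

Let $I_G\subset\R[G]$ be the augmentation ideal, and put
$$M_G=\U\otimes_{\R[G]}I_G,\qquad e_g=1\otimes(g-1).$$
The elements $e_g$ with $g\in P$ generate $M_G$ over $\U,$ and
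\begin{equation}\label{cocycle}
e_{gh}=e_g+ge_h.
\end{equation}
The exact sequence $0\to H_1(G;\U)\to M_G\to\U\to H_0(G;\U)\to0$ gives
\begin{equation}\label{dim}
\dim M_G=1+\bb(G).
\end{equation}

\section{Obstructed matrices}

A {\em cut} is a subset $\xi\subset G$ such that $h<g\in\xi$ implies $h\in\xi.$ We
allow $\emptyset$ and $G.$ Cuts are linearly ordered by inclusion, for which we
also write $<,$ and $G$ acts on them preserving this order.

Let $\Lambda$ be an $R$-submodule of an $\R[G]$-module $M.$ Since
$g\Lambda\subset h\Lambda$ for $h<g,$ the set
$$v(m)=\{g\in G: m\in g\Lambda\}$$
is a cut for each $m\in M.$ We have $v(0)=G$ and
$$v(gm)=gv(m),\qquad v(\lambda m)=v(m),\qquad v(m+m')\geq\min(v(m),v(m'))$$
for $g\in G$ and $\lambda\in\R\setminus\{0\}.$

In this section a matrix $a=(a_{ij})$ is always finite, has entries in $\R[G],$
and has no zero rows. Let $J$ be its set of columns. A {\em term} of the $i$-th
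row is a pair $(j,h)$ with $h$ in the support of $a_{ij}.$ A vector
$\eps\in\{\pm1\}^J$ gives this term a sign, namely $\eps_j$ times the sign of the
coefficient of $h$ in $a_{ij}.$

\begin{definition}
A vector $\eps$ balances a row if that row has terms of both signs. A matrix is
obstructed if no $\eps$ balances all of its rows.
\end{definition}

For real matrices this is a variant of the notion of an $L$-matrix \cite{KLM}.
Observe that $\eps$ and $-\eps$ balance the same rows. Also, an obstructed matrix
stays obstructed when terms are deleted, as long as each row keeps at least one.

We call $a$ {\em tight} for cuts $\xi_j$ and $\eta_i$ if $h\xi_j=\eta_i$ for every
term $(j,h)$ of the $i$-th row and every $i.$

\begin{proposition}\label{push}
Let $\Lambda\subset M$ be saturated, let $m_j\in M$ for $j\in J,$ and put
$r_i=\sum_ja_{ij}m_j.$ Suppose that $a$ is obstructed and tight for
$\xi_j,\eta_i,$ and that $v(r_i)>\eta_i$ for all $i.$ Then $v(m_j)>\xi_j$ for
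some $j.$
\end{proposition}

We first explain how the proposition is applied. For any $a$ and $m_j,$ let
$\mu_i$ be the least of the cuts $hv(m_j),$ taken over the terms $(j,h)$ of the
$i$-th row. We say that this row {\em cancels} if $v(r_i)>\mu_i.$ The
{\em initial matrix} $a^0$ is obtained by deleting from each row the terms with
$hv(m_j)>\mu_i.$ It is tight for the cuts $v(m_j)$ and $\mu_i.$ If all rows
cancel, then $v(\sum_ja^0_{ij}m_j)>\mu_i$ for all $i.$ Since $v(m_j)>v(m_j)$ is
absurd, we obtain:
\begin{quote}
$(*)$ If $\Lambda$ is saturated, all rows of $a$ cancel, and Proposition
\ref{push} holds for $a^0,$ then neither $a^0$ nor $a$ is obstructed.
\end{quote}

\begin{proof}[Proof of Proposition \ref{push}]
We use induction on the total number of terms of $a,$ for all $M$ and $\Lambda$
at once.

{\it Step 1: normalization.} Consider the bipartite graph which joins the row $i$
to the column $j$ when $a_{ij}\ne0.$ One of its components is obstructed, so we
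may assume that the graph is connected. Choose a spanning tree, and for each of
its edges choose $h_{ij}$ in the support of $a_{ij}.$ There are $u_i,w_j\in G$
with $u_ih_{ij}w_j^{-1}=1$ on all edges of the tree. Replace
$a_{ij},m_j,\xi_j,\eta_i$ by $u_ia_{ij}w_j^{-1},w_jm_j,w_j\xi_j,u_i\eta_i.$ This
changes neither the hypotheses nor the conclusion.

Let $\Sigma$ be the union of the supports of the entries and let
$\Gamma=\langle\Sigma\rangle.$ Note that $1\in\Sigma.$ By the choice of the
$u_i$ and $w_j,$ whenever $a$ is tight for a family of cuts, these cuts are all
equal and $\Gamma$-invariant. In particular, all $\xi_j$ and $\eta_i$ are equal
to one $\Gamma$-invariant cut $\xi.$

If $\Gamma=1,$ then $a$ is a real matrix. Its kernel contains no vector with all
coordinates non-zero, since the signs of such a vector would balance every row.
Hence the kernel lies in a coordinate hyperplane. Some $m_j$ is then a real linear
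combination of the $r_i,$ and $v(m_j)>\xi.$ So we assume that $\Gamma\ne1.$

{\it Step 2: a sequence of scales.} Choose $g\notin\xi$ which belongs to all the
cuts $v(r_i).$ Replace $\xi$ by the union of all $\Gamma$-invariant cuts not
containing $g.$ This preserves the hypotheses and strengthens the conclusion. Now
\begin{equation}\label{nofix}
\text{every $\Gamma$-invariant cut larger than $\xi$ contains $g.$}
\end{equation}

The set $G\setminus\xi$ is $\Gamma$-invariant. It has no least element, because
such an element would be fixed by $\Gamma.$ Let $k=|J|$ and $g_{k+1}=g.$ For
$l=k,\dots,0$ choose $g_l\notin\xi$ smaller than all $h^{-1}h'g_{l+1}$ with
$h,h'\in\Sigma.$ Then $g_0<g_1<\dots<g_{k+1}$ and
\begin{equation}\label{scales}
hg_l<h'g_{l+1}\quad\text{for all } h,h'\in\Sigma.
\end{equation}

Put $E=\sum_jRg_0^{-1}m_j$ and $\Lambda'=\overline{\Lambda+E},$ and let $v'$ be the
function associated with $\Lambda'.$ Then $v'\geq v,$ and $g_0\in v'(m_j)$ for all
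$j.$ Let $d_j$ be the largest $l$ such that $g_l\in v'(m_j).$

If $d_j\geq1$ for all $j,$ then
$g_0^{-1}m_j\in g_0^{-1}g_1\Lambda'\subset\m\Lambda'.$ By Lemma \ref{nakayama}(2),
$E\subset\Lambda.$ Hence $g_0\in v(m_j)$ for all $j,$ and we are done.

{\it Step 3: the low columns.} Suppose now that some $d_j$ is $0.$ Then some
$l\in\{1,\dots,k\}$ is different from all the $d_j.$ The set $L=\{j:d_j<l\}$ is
non-empty, and
$$g_l\notin v'(m_j)\ \text{ for } j\in L,\qquad
g_{l+1}\in v'(m_j)\ \text{ for } j\notin L.$$
Let $b$ be the submatrix of $a$ formed by the columns in $L$ and the rows that
have a term in these columns.

We claim that every row of $b$ cancels with respect to $v'.$ Let $(j,h)$ be a term
of the $i$-th row of $b.$ Then $hg_l\notin hv'(m_j).$ On the other hand, by
(\ref{scales}), $hg_l$ belongs to $v'(r_i),$ and to $v'(h'm_{j'})$ for all
$j'\notin L$ and $h'\in\Sigma.$ Therefore it belongs to
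$v'(\sum_{j'\in L}a_{ij'}m_{j'}),$ which proves the claim.

The initial matrix $b^0$ has fewer terms than $a.$ Otherwise $L=J$ and $a$ is
tight for a family of cuts that includes the $v'(m_j).$ By Step 1 these cuts are
$\Gamma$-invariant. But they contain $g_0\notin\xi$ and do not contain $g,$ which
contradicts (\ref{nofix}). By the inductive hypothesis and $(*),$ some
$\eps\in\{\pm1\}^L$ balances all rows of $b.$

Every extension of $\eps$ to $J$ balances the corresponding rows of $a.$ Since $a$
is obstructed, its remaining rows form an obstructed matrix with columns
$J\setminus L.$ This matrix is tight for $\xi$ and has fewer terms than $a.$ The
inductive hypothesis, applied with the original $\Lambda,$ gives $j\notin L$ with
$v(m_j)>\xi.$
\end{proof}

\begin{corollary}\label{balance}
If $\Lambda$ is saturated and every row of a matrix cancels, then some sign vector
balances all of its rows.
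\end{corollary}

\section{Forced inequalities}\label{s-forced}

For $F\subset P,$ let $\Lambda_F\subset M_G$ be the smallest saturated submodule
containing $e_f$ for all $f\in F.$ If $g$ is a product of elements of $F,$ then
$e_g\in\Lambda_F$ by (\ref{cocycle}). The following analogue of Farkas' lemma says
that the same is true whatever the reason why $F$ forces $g.$

\begin{proposition}\label{farkas}
If $F$ forces $g,$ then $e_g\in\Lambda_F.$
\end{proposition}

\begin{proof}
Suppose that $e_g\notin\Lambda_F,$ and let $v$ be associated with $\Lambda_F.$
Take $\Delta$ as in Proposition \ref{finite}. Let $J\subset P$ consist of $g$ and
of the elements $s,t,st$ for $(s,t)\in\Delta.$ The equations
\begin{equation}\label{row}
e_s+se_t-e_{st}=0,\qquad (s,t)\in\Delta,
\end{equation}
are the rows of a matrix with columns $J.$ A sign vector fails to balance the row
(\ref{row}) exactly when it satisfies (\ref{triangle}).

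Put $K=\{j\in J:e_j\notin\Lambda_F\}.$ Then $g\in K$ and $K\cap F=\emptyset.$ Let
$b$ be the submatrix formed by the columns in $K$ and the rows $(s,t)$ for which
$s\in K$ or $st\in K.$

Every row of $b$ cancels. Indeed, it has a term $(j,1)$ with $j\in K,$ and
$1\notin v(e_j).$ By (\ref{row}), the sum of the row is, up to sign, the sum of
the terms with columns outside $K.$ These lie in $\Lambda_F,$ so the cut of the
sum does contain $1.$

By Corollary \ref{balance}, some $\eps\in\{\pm1\}^K$ balances all rows of $b.$
Replacing $\eps$ by $-\eps$ if necessary, we get $\eps(g)=-1.$ Extend $\eps$ by $1$
on $P\setminus K,$ so that $\eps|_F=1.$ The rows (\ref{row}) that give rows of $b$
are balanced. In all other rows $\eps(s)=\eps(st)=1,$ so they are balanced too.
This contradicts the choice of $\Delta.$
\end{proof}

\begin{proposition}\label{rank}
Let $H$ be a non-trivial subgroup of $G,$ and let $F\subset P$ be such that
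$F\setminus H$ is finite. If $e_g\in\Lambda_F$ for all $g\in P,$ then
$\bb(G)\leq\bb(H).$
\end{proposition}

\begin{proof}
Let $N\subset M_G$ be the $\U$-submodule generated by the $e_h,$ $h\in H.$ It is
saturated by Lemma \ref{linnell}. Put $E=\sum_{f\in F\setminus H}Re_f$ and
$\Lambda=\overline{N+E}.$ Then $\Lambda$ contains $\Lambda_F,$ and hence all $e_g$
with $g\in P.$ For $1<x<y$ it follows that
$$e_y-e_x=xe_{x^{-1}y}\in\m\Lambda.$$
Choose $u\in H\cap P.$ For $f\in F$ both $u$ and $fu$ are positive, so
$$e_f=(1-f)e_u+(e_{fu}-e_u)\in N+\m\Lambda.$$
By Lemma \ref{nakayama}(2), $E\subset N.$ Thus $\Lambda=N,$ and therefore $N=M_G.$
Since $N$ is a quotient of $\U\otimes_{\U(H)}M_H,$ formula (\ref{dim}) gives
$1+\bb(G)\leq1+\bb(H).$
\end{proof}

\begin{theorem}\label{general}
Let $H$ be a non-trivial subgroup of $G,$ let $F\subset P$ be such that
$F\setminus H$ is finite, and let $\Phi$ be the set of elements forced by $F.$ If
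$\Phi\cap g\Phi\ne\emptyset$ for every $g\in P,$ then $\bb(G)\leq\bb(H).$
\end{theorem}

\begin{proof}
Let $g\in P$ and $w\in\Phi\cap g\Phi.$ By Proposition \ref{farkas}, both $e_w$ and
$e_{g^{-1}w}$ lie in $\Lambda_F.$ Hence so does $e_g=e_w-ge_{g^{-1}w},$ and
Proposition \ref{rank} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $H\ne1.$ The orderings of $G$ that agree with $<$ on $H$ form a closed subset
of $LO(G).$ If $<$ is isolated in this subset, then $F_0\cup(P\cap H)$ forces all
of $P$ for some finite $F_0\subset P.$ Since $g^2\in P\cap gP$ for $g\in P,$
Theorem \ref{general} gives $\bb(G)\leq\bb(H).$ This proves (2) for $H\ne1.$

An ordering isolated in $LO(G)$ is also isolated among the orderings that agree
with it on an infinite cyclic subgroup. As $\bb(\Z)=0,$ this proves (1), which is
also the case $H=1$ of (2).
\end{proof}

\section{Applications}

Recall that a limit group is a finitely generated fully residually free group.

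\begin{corollary}\label{list}
$LO(G)$ is a Cantor set in each of the following cases:\\
(1) $G$ is a non-abelian limit group;\\
(2) $G$ is left-orderable and has a presentation with $n$ generators and at most
$n-2$ relators;\\
(3) $G$ is a torsion-free one-relator group with at least three generators;\\
(4) $G$ is the fundamental group of a compact, orientable, irreducible
$3$-manifold with a boundary component of genus at least two.
\end{corollary}

\begin{proof}
(1) Being residually free, $G$ is left-orderable. It is a limit of marked
non-abelian free groups, and $\bb$ is upper semicontinuous on the space of marked
groups \cite{Pi}. Hence $\bb(G)\geq1.$

(2) By Fox calculus, $M_G$ has a presentation with $n$ generators and at most
$n-2$ relations. So $\dim M_G\geq2,$ and $\bb(G)\geq1$ by (\ref{dim}).

(3) Such groups are locally indicable \cite{Br,Ho}, hence left-orderable
\cite{BH}, and (2) applies.

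(4) The manifold has positive first Betti number, so $G$ is left-orderable
\cite{BRW}. It is homotopy equivalent to a finite $2$-complex of negative Euler
characteristic, and (2) applies.
\end{proof}

Part (2) includes the groups of \cite{Mc,Na,ABR} mentioned in Section 1. The
theorem of \cite{Ri} also follows, since $\bb(A*B)\geq1$ for infinite groups $A$
and $B.$ Note also that the condition $\bb>0$ is invariant under
commensurability, whereas the absence of isolated orderings is not \cite{MMRT}.

The orderings near a given one cannot all be obtained by moving a base point in
one action. Let $G$ act on $\R$ by increasing homeomorphisms with no global fixed
point. We say that an ordering {\em comes from} $x\in\R$ if every $g$ with $gx>x$
is positive in it.

\begin{corollary}
If $\bb(G)>0,$ then the orderings that come from the points of a given action form
a meagre subset of $LO(G).$
\end{corollary}

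\begin{proof}
The set $Y_n$ of orderings that come from points of $[-n,n]$ is the projection of
a closed subset of $LO(G)\times[-n,n],$ so it is closed. Suppose that $<$ is an
interior point of $Y_n.$ Then some finite $F\subset P$ forces every $w$ with
$w(-n)>n.$ All orbits are unbounded above, so for any $g$ there is $w$ with
$w(-n)>\max(n,g(n)).$ Both $w$ and $g^{-1}w$ are forced by $F.$ Theorem
\ref{general}, with $H$ cyclic, gives $\bb(G)=0.$
\end{proof}

The cone $P$ is {\em coarsely connected} if there is a finite $F\subset P$ such
that every $g\in P$ is joined to $1$ by a path in $P\cup\{1\}$ whose steps are
right multiplications by elements of $F\cup F^{-1}.$ In a finitely generated
group, a cone described by a regular language has this property \cite{AABR}. The
next statement was known for free products and limit groups \cite{HS,AABR}.

\begin{corollary}
If $\bb(G)>0,$ then no positive cone of $G$ is coarsely connected.
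\end{corollary}

\begin{proof}
A path as above writes $e_g$ as a sum of elements $\pm xe_f$ with $x\geq1$ and
$f\in F.$ Apply Proposition \ref{rank} with $H$ cyclic.
\end{proof}

The same method produces orderings of modules.

\begin{theorem}
If $G$ is left-orderable, then every $\U$-module $M$ has a $G$-invariant
translation-invariant linear order. In particular, $\ell^2(G)\rtimes G$ is
left-orderable.
\end{theorem}

\begin{proof}
Consider all non-trivial $\R[G]$-linear relations among the non-zero elements of
$M.$ The submodule $\Lambda=0$ is saturated by Lemma \ref{linnell}, and
$v(m)=\emptyset$ for $m\ne0,$ so each of these relations cancels. By Corollary
\ref{balance} and compactness, some $\eps:M\setminus\{0\}\to\{\pm1\}$ balances all
of them. The relations expressing $-m,$ $gm$ and $m+m'$ in terms of $m$ and $m'$
show that $\eps^{-1}(1)$ is the positive cone of an invariant order. The last
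claim follows since $\ell^2(G)$ embeds in $\U$ as a $G$-module.
\end{proof}

\noindent{\bf Example:} The numbers in Corollary \ref{list}(2) and (3) cannot be
improved. In the one-relator group $\langle a,b\mid ba^nb=a\rangle,$ $n\geq1,$ the
semi-group generated by $a$ and $b$ is a positive cone \cite{DD,Na2}, so
$\{a,b\}$ isolates an ordering. Here the mechanism of Proposition \ref{rank} is
visible in the relation itself, which gives
$$\bigl(1-b(1+a+\dots+a^{n-1})\bigr)e_a=(1+ba^n)e_b.$$
Both coefficients lie in $1+\m,$ so $M_G$ is cyclic. The converse of Theorem
\ref{main}(1) is false, since $LO(\Z^2)$ is a Cantor set \cite{Si}.

\medskip

Our argument does not apply to bi-orderings, because invariance under conjugation
does not lead to equations of the form (\ref{row}). The free group of rank two has
no isolated bi-orderings \cite{DM}, and we expect the following.

\begin{conjecture}
A group with positive first $\ell^2$-Betti number has no isolated bi-orderings.
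\end{conjecture}

\section{Acknowledgments}
Besides the arguments of Sikora and Linnell credited above, the proof borrows
several ideas. Saturation is modelled on Cohn's matrix localization. The use of
cuts and their stabilizers comes from Dubrovin's work on rational closures
\cite{Du}. Bounding $\ell^2$-dimensions by means of an ordering of edges is due to
Mineyev \cite{Mi}.

\end{document}
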